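\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\re}{\mathbb{R}}
\newcommand{\cpx}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lmd}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\af}{\alpha}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A Real Macaulay Bound and Flat Truncation]
{A Real Macaulay Bound and the Degree of Flat Truncation}
\author{Claude}
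\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose a polynomial optimization problem, with $n$ variables, $m$ constraints
and degree $d$, has finitely many global minimizers.
Lasserre's hierarchy finds them through a flat truncation of a moment matrix.
How large must this truncation be? The known general bound on its degree is
essentially the number of minimizers, which can be exponential in $n$.
We prove a real counterpart of Macaulay's bound: the isolated points of a set
defined by $m$ inequalities of degree $d$ impose independent conditions on
polynomials of degree $d\,(n+m)^{O(\log n)}$.
Nothing is assumed about complex solutions, singularities or coefficients.
It follows that:
i) flat truncation, exact or asymptotic, never needs more than this
quasi-polynomial degree;
ii) zero-dimensional real radicals have Gr\"obner bases of quasi-polynomial degree;
iii) in any dimension, each component of a real radical is generically
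cut out by equations of quasi-polynomial degree, although its generators may
need exponential degree.
\end{abstract}

\keywords{flat truncation, Lasserre's hierarchy, interpolation degree,
real radical, multiplier ideal}

\subjclass[2020]{90C23, 14P10, 13D40}

\maketitle

\section{Introduction}

Let $f,g_1,\ldots,g_m$ be real polynomials in $x=(x_1,\ldots,x_n)$
of degrees at most $d$. We study the problem
\begin{equation} \label{pop}
\left\{\begin{array}{rl}
\underset{x\in \re^n}{\min} & f(x)\\
\mbox{s.t.}& g_1(x)\geq 0, \ldots, g_m(x) \geq 0.
\end{array}\right.
\end{equation}
Write $K$ for its feasible set, $f_{min}$ for its minimum value and
$S_{min}$ for its set of global minimizers, which we assume is nonempty.
The standard semidefinite method for \eqref{pop} is Lasserre's hierarchy \cite{Las01}.
Nie \cite{Nie13} showed that a rank condition, {\it flat truncation},
is the appropriate certificate of its convergence.
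Two integers enter this certificate: the order $k$ of the relaxation
and the degree $t$ of the truncation.
The order cannot be bounded in terms of $n,m,d$ \cite[\S5]{Nie13}.
The degree can, and it determines the size of the matrix from which
the minimizers are read off. The available bound for it is exponential in $n$.
We prove a bound that is linear in $d$ and quasi-polynomial in $n$ and $m$.

\subsection{Background}

For a space $V$ of polynomials, $V_t$ is the set of its members of degree at most $t$.
Put $g_0=1$ and
\[
d_i=\lceil \deg(g_i)/2\rceil,\qquad d_g=\max\{1,d_1,\ldots,d_m\},\qquad
d_f=\lceil\deg(f)/2\rceil .
\]
A truncated moment sequence $y=(y_\af)_{|\af|\le 2k}$ acts on $\re[x]_{2k}$ by
$\langle x^\af,y\rangle=y_\af$. Its localizing matrix $L^{(k)}_{g_i}(y)$ represents the
quadratic form $p\mapsto\langle g_ip^2,y\rangle$ on $\re[x]_{k-d_i}$, and its
moment matrices are $M_t(y)=(y_{\af+\beta})_{|\af|,|\beta|\le t}$ for $t\le k$.
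The moment relaxation of order $k$ is
\begin{equation} \label{mom}
\min_y \ \langle f,y\rangle \quad\mbox{s.t.}\quad
L^{(k)}_{g_i}(y)\succeq 0\ \ (0\le i\le m),\quad \langle 1,y\rangle=1 .
\end{equation}
A feasible $y$ has a {\it flat truncation of degree} $t$, where
$\max\{d_f,d_g\}\le t\le k$, if
\begin{equation} \label{flat}
\rank M_{t-d_g}(y)=\rank M_t(y).
\end{equation}
By a theorem of Curto and Fialkow \cite{CF05}, the truncation
$y|_{2t}=(y_\af)_{|\af|\le 2t}$ is then the moment sequence of a probability measure
on $K$ with $\rank M_t(y)$ atoms. If $y$ is also optimal, then
$\langle f,y\rangle\le f_{min}$, so the atoms belong to $S_{min}$.
They can be computed by linear algebra \cite{HL05}.

Suppose $S_{min}$ is finite. Under generic assumptions, finite convergence of the
hierarchy is equivalent to flat truncation of all optimizers of \eqref{mom}
for large $k$ \cite[Theorem~2.2]{Nie13}. There is an asymptotic statement as well.
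Assume the archimedean condition, that is,
$a-\|x\|^2=\sum_{i=0}^m\sigma_ig_i$ for some number $a$ and sums of squares $\sigma_i$.
Call a sequence $\{y^{(k)}\}$ {\it asymptotically optimal} if $y^{(k)}$ is feasible
at order $k$ and $\langle f,y^{(k)}\rangle\to f_{min}$. For such a sequence and
\begin{equation} \label{nie-bound}
t\ \ge\ \max\{d_f,\ d_g+|S_{min}|-1\},
\end{equation}
the truncations $y^{(k)}|_{2t}$ are bounded, and each of their limit points is flat and
represented by a probability measure on $S_{min}$ \cite[Theorem~3.3]{Nie13}.

\subsection{The degree of flat truncation}

For $S\subseteq\cpx^n$, let $I(S)\subseteq\cpx[x]$ be its vanishing ideal and
\[
H_S(t):=\dim\,\cpx[x]_t/I(S)_t
\]
its Hilbert function. A finite set $S$ {\it imposes independent conditions in degree} $t$
if $H_S(t)=|S|$. The least such $t$ is the {\it interpolation degree} $\iota(S)$.
The moment sequence $y$ of a positive measure with support $S$ satisfies
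\begin{equation} \label{rank=H}
\rank M_t(y)=H_S(t).
\end{equation}
So the degree of flat truncation is governed by $\iota(S_{min})$.
Baldi and Mourrain \cite{BM} develop this connection and characterize when flat
truncation occurs. The bound \eqref{nie-bound} corresponds to the estimate
$\iota(S)\le|S|-1$.

Over the complex numbers, much more is true. Macaulay's bound (cf.~\cite{Laz83}),
as extended by Chardin and Philippon \cite{CP99}, says that the isolated
{\it complex} solutions of equations of degree $d$ impose independent conditions
in degree $n(d-1)$. The grid $\{1,\ldots,d\}^n$ attains this bound.

This says nothing about an isolated {\it real} solution that lies on a complex
component of positive dimension. Adding optimality conditions does not remove
such components: the gradient of $(x_1^2+x_2^2)^2$ vanishes on two complex lines.
The ability to ignore them is a main attraction of moment methods \cite{LLR08,BB26}.
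To our knowledge, the best general estimate of $\iota(S)$ for a finite real variety $S$
has been the bound $d(2d-1)^{n-1}$ on its cardinality \cite{Mil64}.
The degree bounds for real radicals in \cite{Neu98,SYZ21} are also at least exponential
in $n$. The next example shows where the difficulty lies.

\begin{exm} \label{ex:fermat}
Let $r\ge2$, $N=2^r$ and $q=x_1^2+x_2^2$. In the $n=3r+5$ variables
$x_1,x_2,u_i,v_i,w_i$ ($0\le i\le r$), consider the equations
\begin{gather*}
u_0=qx_1,\qquad v_0=qx_2,\qquad w_0=q,\qquad u_r+v_r=w_r,\\
u_{i+1}=u_i^2,\qquad v_{i+1}=v_i^2,\qquad w_{i+1}=w_i^2\qquad(0\le i<r).
\end{gather*}
They have degree at most three. Their solution set is a graph over the plane curve
$q^N(x_1^N+x_2^N-1)=0$. Hence the real solutions are the origin and an oval.
The Zariski closure of the oval is the graph over the complex Fermat curve.
It meets the complex line
\[
\Lambda=\{(\zeta,\sqrt{-1}\,\zeta,0,\ldots,0):\ \zeta\in\cpx\}
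\]
in the $N$ points with $2\zeta^N=1$. So a polynomial of degree less than $N$
that vanishes on the oval vanishes on $\Lambda$, and in particular at the origin.
Thus exponential degree is needed to separate the isolated real solution from the others,
and to generate either the ideal of the oval or the whole real radical.

Now add the equation $q=\eps$, with $\eps\ne0$. All complex solutions become isolated,
so they impose independent conditions in degree $2n$. As $\eps\to0$, some of them tend to
the $N$ points on $\Lambda$, whose interpolation degree is $N-1$. Macaulay's bound therefore
does not pass to limits, and perturbation alone cannot give a real version of it.
\qed
\end{exm}

\subsection{Contributions}

We show that the exponential behavior of Example~\ref{ex:fermat} cannot occur
among isolated real points. For positive integers $n,\ell,d$, put
\begin{equation} \label{def:T}
R:=n^2(\ell+4),\qquad T(n,\ell,d):=d\,R^{\,4\lfloor\log_2n\rfloor+5}.
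\end{equation}

First, the isolated points of a subset of $\re^n$ defined by $\ell$ weak inequalities
of degree at most $d$ impose independent conditions in degree $T(n,\ell,d)$.
Any number of equations counts as one inequality of twice the degree.
This is our main theorem, and Section~\ref{sec:main} proves it.

Second, $|S_{min}|-1$ can be replaced by $T(n,m+1,d)$ in \eqref{nie-bound}.
The same degree suffices whenever an optimizer of \eqref{mom} has a flat truncation
and $S_{min}$ is finite. See Section~\ref{sec:flat}.

Third, in Section~\ref{sec:app} we bound the degrees of zero-dimensional real radicals.
We also obtain a real version of the Chardin--Philippon lower bound on Hilbert
functions, together with generic equations, for components of any dimension.

Section~\ref{sec:disc} describes what remains open.

\section{Interpolation at Isolated Real Points}
\label{sec:main}

For use in positive dimension, we prove the main theorem over any subfield
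$\F\subseteq\re$. Fix $h_1,\ldots,h_\ell\in\F[x]_d$ and let
\[
W:=\{x\in\re^n:\ h_1(x)\ge0,\ldots,h_\ell(x)\ge0\}.
\]
Let $\Gamma$ be the group of field automorphisms of $\cpx$ that fix $\F$ pointwise.
Call a finite set $S\subset\cpx^n$ {\it admissible} if it is $\Gamma$-stable and
each of its orbits contains an isolated point of $W$.
For $\F=\re$, the admissible sets are just the sets of isolated points of $W$.
If $S$ is admissible, then $I(S)_t$ has a basis in $\F[x]$, because its reduced
echelon basis is fixed by $\Gamma$.

\begin{theorem} \label{thm:main}
Every admissible set imposes independent conditions in degree $T(n,\ell,d)$.
In particular, so does the set of all isolated points of $W$.
\end{theorem}

\begin{remark}
1) The set $W$ may be unbounded and may have parts of positive dimension.
2) For equations $\phi_1=\cdots=\phi_r=0$ of degree at most $d$, take $\ell=1$ and
$h_1=-\sum_i\phi_i^2$. The bound becomes $T(n,1,2d)=d\,n^{O(\log n)}$, whatever $r$ is.
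3) The grid shows that the linear dependence on $d$ is optimal.
\end{remark}

The proof keeps the points on a smooth variety of some dimension $e$, cut out by
equations of controlled degree. Initially this variety is $\cpx^n$.
Real isolation forces the Hilbert function to reach the fraction $e!\,R^{-e}$ of $|S|$
in a degree that is larger only by a polynomial factor.
This fraction is small, but it suffices to produce $e/2$ new equations with
independent gradients at some point. So $e$ drops to zero in about $\log_2n$ rounds.

\subsection{Charts}

A {\it chart of type} $(e,\lmd)$ for an admissible set $S$ consists of $c=n-e$ polynomials
$p_1,\ldots,p_c\in\F[x]_\lmd$ that vanish on $S$, and a $c\times c$ minor $\Delta$ of
their Jacobian matrix that vanishes nowhere on $S$. We always require $\lmd\ge d$.
The empty family, with $\Delta=1$, is a chart of type $(n,d)$.

Fix a chart with $e\ge1$. Split the variables as $x=(u,w)$, with $u=(u_1,\ldots,u_e)$, so that
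$\Delta=\det(\partial p/\partial w)$. Near $s\in S$ the variety
$A=\{p_1=\cdots=p_c=0\}$ is the graph of an analytic map $w_s(u)$.
For a polynomial $P$, put $P_s(u):=P(u,w_s(u))$, and let $\ord_sP$ be the
order of vanishing of $P_s$ at $u(s)$. Define
\[
\xi_iP:=\det\frac{\partial(P,p_1,\ldots,p_c)}{\partial(u_i,w)},\qquad
\xi^\af:=\xi_1^{\af_1}\cdots\xi_e^{\af_e}.
\]
Each $\xi_i$ raises degrees by at most $c\lmd$, and
$(\xi_iP)_s=\Delta_s\,\partial P_s/\partial u_i$ by the Schur complement formula.
By induction,
\begin{equation} \label{xi}
(\xi^\af P)_s=\Delta_s^{|\af|}\,\partial^\af P_s+
\sum_{|\beta|<|\af|}a_{\af\beta}\,\partial^\beta P_s
\end{equation}
for analytic functions $a_{\af\beta}$ near $u(s)$. Hence $\ord_sP>r$ if and only if
$(\xi^\af P)(s)=0$ for all $|\af|\le r$.

We need two lemmas. The first is the classical Bezoutian construction.

\begin{lem} \label{lem:bez}
Let $\mc{V}$ be an integral domain and let $z\in\mc{V}^n$ be a zero of
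$G=(G_1,\ldots,G_n)\in\mc{V}[x]^n$. There is $B\in\mc{V}[x]$, of degree at most
$\sum_i\deg G_i$, such that $B(z)=\det(\partial G/\partial x)(z)$ and $B(z')=0$
for every other zero $z'\in\mc{V}^n$ of $G$.
\end{lem}

\begin{proof}
Expanding at $z$, write $G(x)=C(x)(x-z)$, where row $i$ of the matrix $C$ has degree
less than $\deg G_i$. Then $C(z)$ is the Jacobian matrix at $z$, and $C(z')(z'-z)=0$.
Take $B=\det C$.
\end{proof}

The second lemma compares a polynomial that vanishes to high order on $S$ with
polynomials of lower degree that merely vanish on $S$.
It is a relative version of an argument of Ein, Lazarsfeld and Smith \cite{ELS01}.
The control of degrees goes back to Waldschmidt and Skoda, and to
Esnault and Viehweg \cite{EV83}.
We use the following properties of the multiplier ideal $\mc{J}(X,D)$ of an
effective $\Q$-divisor $D$ on a smooth complex variety $X$; see \cite[Chapter~9]{PAG}.

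\begin{itemize}
\item[(J1)] If a divisorial valuation $\nu$ centered at a point $s$ has log discrepancy at
most $\nu(D)$, then $\mc{J}(X,D)$ vanishes at $s$. For a monomial valuation with positive
integer weights on local coordinates, the log discrepancy is the sum of the weights.

\item[(J2)] If $D$ is a divisor on $\cpx^n$ of degree at most an integer $\mu$, then
$\mc{J}(\cpx^n,D)$ is generated by polynomials of degree at most $\mu$.
This is Nadel vanishing combined with Castelnuovo--Mumford regularity, applied to the
closure of $D$ in $\mathbb{P}^n$ \cite[\S9.4]{PAG}.

\item[(J3)] If $H\subset X$ is a smooth irreducible hypersurface not contained in the support
of $D$, and $0<\eps\le1$ is rational, then
$\mc{J}(H,D|_H)\subseteq\mc{J}(X,D+(1-\eps)H)\cdot\mc{O}_H$ \cite[Theorem~9.5.1]{PAG}.

\item[(J4)] One has $\mc{J}(X,D_1+D_2)\subseteq\mc{J}(X,D_1)\,\mc{J}(X,D_2)$ \cite{DEL00},
and $\mc{J}(X,\dv P)=(P)$ for a nonzero regular function $P$.
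\end{itemize}

\begin{lem} \label{lem:root}
Suppose $S$ has a chart of type $(e,\lmd)$ with $e\ge1$. Let $j,t,\mu$ be positive
integers with $c\lmd+t/j\le\mu$. If $P\in\cpx[x]_t$ satisfies $\ord_sP>ej$
for all $s\in S$, then
\[
P\in\big(I(S)_\mu\cdot\mc{O}_{A,s}\big)^j\qquad\mbox{for all } s\in S .
\]
\end{lem}

\begin{proof}
We may assume $P\neq0$. Put $a=ej+1$ and $\eps=1/(nja)$, and consider
\[
D=(1-\eps)\sum_{i=1}^c\dv p_i+\frac1j\dv P .
\]
At $s\in S$, the functions $u-u(s)$ and $p$ are local coordinates.
Let $\nu$ be the monomial valuation with weight $1$ on the former and weight $a$ on the latter.
Then $\nu(P)\ge a$, so
\[
\nu(D)\ \ge\ (1-\eps)ca+\frac aj\ =\ ca+e+\frac1j-\eps ca\ \ge\ ca+e .
\]
By (J1), $\mc{J}(\cpx^n,D)\subseteq I(S)$. Since $\deg D\le\mu$, (J2) shows that
$\mc{J}(\cpx^n,D)$ lies in the ideal generated by $I(S)_\mu$.

Fix $s$. If $P_s\equiv0$, there is nothing to prove. Otherwise, pass to a Zariski
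neighborhood of $s$ in which all the varieties $\{p_1=\cdots=p_i=0\}$ are smooth and
irreducible. Apply (J3) $c$ times, restricting to these varieties in turn.
The $i$-th restriction removes the term $(1-\eps)\dv p_i$. We get, near $s$,
\[
\mc{J}\big(A,\tfrac1j\dv P|_A\big)\ \subseteq\ \mc{J}(\cpx^n,D)\cdot\mc{O}_A
\ \subseteq\ I(S)_\mu\cdot\mc{O}_A .
\]
By (J4), $P|_A$ lies in the $j$-th power of the ideal on the left.
\end{proof}

\subsection{A lower bound for the Hilbert function}

Real isolation is used only in the next proposition. We replace the points by
nondegenerate critical points, as in the critical point method (cf.~\cite{BPR06}).
To control the passage to the limit, we bound their Hessians from below by
Aleksandrov's gradient map argument (cf.~\cite[\S9.1]{GT01}).

\begin{pro} \label{pro:count}
If an admissible set $S$ has a chart of type $(e,\lmd)$ with $e\ge1$, then
\[
H_S\big((n+1)R\lmd\big)\ \ge\ e!\,R^{-e}\,|S| .
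\]
\end{pro}

\begin{proof}
Put
\[
\mu=3n\lmd,\qquad j=e(\ell+3),\qquad t=c\lmd+e(c\lmd+2\mu+\ell d).
\]
Since $\ell\ge1$, $c\le n-1$ and $d\le\lmd$, we have
\begin{equation} \label{budget}
c\lmd+\frac tj\ \le\ c\lmd+\frac{c\lmd}2+\frac\mu2+\lmd\ \le\ \mu .
\end{equation}
Let $q_1,\ldots,q_N\in\F[x]$ be a basis of $I(S)_\mu$. With a parameter $\eta$, define
\[
\Phi:=\Big(\eta^2-\sum_{i=1}^Nq_i^2\Big)\prod_{i=1}^\ell(h_i+\eta),
\qquad\kappa:=\eta^{\ell+2}.
\]
For $\theta\in\Q^e$, consider the square system
\[
G:=\big(\xi_1\Phi-\kappa\theta_1\Delta,\ \ldots,\ \xi_e\Phi-\kappa\theta_e\Delta,\
p_1,\ldots,p_c\big).
\]
It has coefficients in $\F[\eta]$, and its degrees in $x$ add up to at most $t$.
Let $\mc{V}=\bigcup_{r\ge1}\cpx[[\eta^{1/r}]]$, with the valuation normalized by
$\val\eta=1$.

\medskip\noindent
{\bf Step 1}\quad We find $\theta$ and, for each $s\in S$, a zero $z_s\in\mc{V}^n$ of $G$
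with constant term $s$, such that
\begin{equation} \label{vals}
\val q_i(z_s)\ge1\quad(1\le i\le N),\qquad
\val\det\frac{\partial G}{\partial x}(z_s)\le e(\ell+2)<j .
\end{equation}

First let $s\in S$ be an isolated point of $W$. Choose a closed ball $U\subset\re^e$,
with center $u(s)$ and radius at most $1/2$, on which $w_s$ is analytic and over which the
graph of $w_s$ meets $W$ only in $s$. On $U$, the map $w_s$ is real and semialgebraic.
For $\eta>0$, let
\[
U_\eta:=\Big\{u\in U:\ \sum_i(q_i)_s(u)^2\le\eta^2,\ \
(h_i)_s(u)\ge-\eta\ \ (1\le i\le\ell)\Big\}.
\]
These compact sets decrease to $\{u(s)\}$ as $\eta\to0$. So $\vol U_\eta\to0$, and
$U_\eta$ lies in the interior of $U$ when $\eta$ is small. For such $\eta$, the function
$\Phi_s$ vanishes on the boundary of $U_\eta$, whereas $\Phi_s(u(s))\ge\kappa$.

Let $\theta\in\re^e$ with $\|\theta\|\le1$. The function
$\Phi_s(u)-\kappa\,\theta^T(u-u(s))$ is at least $\kappa$ at $u(s)$ and at most
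$\kappa/2$ on the boundary of $U_\eta$. It therefore has an interior maximizer, and
\begin{equation} \label{crit}
\nabla\Phi_s(u)=\kappa\theta
\end{equation}
has a solution in $U_\eta$. Let $E_\eta$ be the set of those $\theta$ for which some solution
of \eqref{crit} in $U_\eta$ has $|\det\nabla^2\Phi_s|\le\kappa^e$.
The area formula for the map $\kappa^{-1}\nabla\Phi_s$ gives
$\vol E_\eta\le\vol U_\eta\to0$. By Fatou's lemma, the set
\[
E(s):=\{\theta:\ \theta\in E_\eta\mbox{ for all sufficiently small }\eta>0\}
\]
has measure zero. It is semialgebraic, so it is nowhere dense.
Fix a rational $\theta$ in the unit ball that avoids $E(s)$ for each of the finitely many
points $s$ under consideration.

For each such $s$, the set $\{\eta>0:\theta\in E_\eta\}$ is semialgebraic and contains no
interval $(0,\eta_0)$. Hence it is disjoint from some such interval.
Choose a solution $u(\eta)\in U_\eta$ of \eqref{crit} that depends semialgebraically on $\eta$.
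Then $z_s:=(u(\eta),w_s(u(\eta)))$ tends to $s$ as $\eta\to0$, and it is given by
convergent Puiseux series (cf.~\cite[Chapter~3]{BPR06}).
It satisfies $G(z_s)=0$ and $|q_i(z_s)|\le\eta$. On $A$, the first $e$ entries of $G$
equal $\Delta_s(\nabla\Phi_s-\kappa\theta)$. The Schur complement formula thus yields
\[
\Big|\det\frac{\partial G}{\partial x}(z_s)\Big|
=|\Delta(z_s)|^{e+1}\,\big|\det\nabla^2\Phi_s(u(\eta))\big|
\ \ge\ |\Delta(z_s)|^{e+1}\kappa^e .
\]
Since $\Delta(s)\neq0$, this proves \eqref{vals} for $s$.

Any other point of $S$ has the form $\sigma(s)$, with $s$ as above and $\sigma\in\Gamma$.
Define $z_{\sigma(s)}$ by applying $\sigma$ to the coefficients of the formal series $z_s$.
Because $G$ and the $q_i$ are defined over $\F$, this series has the required properties.

\medskip\noindent
{\bf Step 2}\quad We show that the subspace
\[
\mc{N}:=\{P\in\cpx[x]_t:\ \ord_sP>ej\mbox{ for all }s\in S\}
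\]
has codimension at least $|S|$ in $\cpx[x]_t$.
Evaluation at $z_s$ is a homomorphism $\mc{O}_{A,s}\to\mc{V}$. So Lemma~\ref{lem:root},
\eqref{budget} and \eqref{vals} imply
\begin{equation} \label{small}
\val P(z_s)\ge j\qquad(P\in\mc{N},\ s\in S).
\end{equation}
The $z_s$ are distinct. Lemma~\ref{lem:bez} and \eqref{vals} give $B_s\in\mc{V}[x]_t$ with
$\val B_s(z_s)<j$ and $B_s(z_{s'})=0$ for $s'\ne s$.
Write $\cpx[x]_t=\mc{N}\oplus\mc{C}$, and let $B_s'$ be the component of $B_s$ in
$\mc{V}\otimes\mc{C}$. By \eqref{small}, $B'_s(z_{s'})\equiv B_s(z_{s'})$ modulo $\eta^j$.
Hence the matrix
\[
\big(B'_s(z_{s'})/B_s(z_s)\big)_{s,s'\in S}
\]
is congruent to the identity modulo the maximal ideal of $\mc{V}$.
The $B'_s$ are therefore linearly independent over $\mc{V}$, and $\dim\mc{C}\ge|S|$.

\medskip\noindent
{\bf Step 3}\quad By \eqref{xi}, $\mc{N}$ is the kernel of the map
$P\mapsto\big((\xi^\af P)|_S\big)_{|\af|\le ej}$. So Step~2 gives
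\[
|S|\ \le\ \binom{ej+e}{e}\,H_S(t+ejc\lmd).
\]
We have $ej+e\le R$, so the binomial coefficient is at most $R^e/e!$.
Moreover, $t\le n^2(\ell+8)\lmd\le2R\lmd$ and $ejc\lmd\le(n-1)R\lmd$.
The proposition follows.
\end{proof}

\subsection{Halving the dimension}

New equations are obtained by differentiating polynomials that vanish to high order.
This device is familiar from the polynomial method, for example from the solution of the
joints problem \cite{GK10}.

\begin{pro} \label{pro:half}
Suppose a nonempty admissible set $S$ has a chart of type $(e,\lmd)$ with $e\ge1$.
Then there is $\Delta'\in\F[x]$, of degree at most $nR^4\lmd$, such that
\[
S':=\{s\in S:\ \Delta'(s)\ne0\}
\]
is nonempty, is admissible, and has a chart of type $(\lfloor e/2\rfloor,R^4\lmd)$.
\end{pro}

\begin{proof}
Put $\gamma=(n+1)R\lmd$, $b=R^2$ and $t=b(\gamma+1)$. Then
\begin{equation} \label{deg2}
t+bc\lmd\ \le\ R^2\big((n+1)R+n\big)\lmd\ \le\ R^4\lmd .
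\end{equation}
For $r\ge0$, let
\[
\mc{N}_r:=\{P\in\cpx[x]_t:\ \ord_sP\ge r\mbox{ for all }s\in S\}.
\]
We estimate the codimension of $\mc{N}_b$ in $\cpx[x]_t$ in two ways.

Choose $S^*\subseteq S$ with $|S^*|=H_S(\gamma)$ that imposes independent conditions in degree
$\gamma$. Let $L_s\in\cpx[x]_\gamma$, for $s\in S^*$, be Lagrange polynomials for $S^*$.
The power $L_s^b$ is a unit at $s$ and vanishes to order at least $b$ at the other points
of $S^*$. So the polynomials
\[
L_s^b\cdot(u-u(s))^\af\qquad(s\in S^*,\ |\af|<b)
\]
are linearly independent modulo $\mc{N}_b$. By Proposition~\ref{pro:count},
\begin{equation} \label{lower}
\codim\mc{N}_b\ \ge\ \binom{b-1+e}{e}|S^*|\ \ge\ \frac{b^e}{e!}\cdot\frac{e!}{R^e}\,|S|
\ =\ b^{e/2}\,|S| .
\end{equation}

For $s\in S$, let $\mc{L}_s$ be the space of linear parts at $u(s)$ of the functions $Q_s$,
where $Q$ ranges over $I(S)_{R^4\lmd}$. Put $\rho=\max_s\dim\mc{L}_s$.
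Let $1\le r<b$ and $P\in\mc{N}_r$, and let $F$ be the part of degree $r$ in the Taylor series
of $P_s$. If $|\af|=r-1$, then $\xi^\af P\in I(S)_{R^4\lmd}$ by \eqref{xi} and \eqref{deg2}.
By \eqref{xi} again, the linear part of $(\xi^\af P)_s$ is
$\Delta(s)^{r-1}\partial^\af F$. So all derivatives of $F$ of order $r-1$ belong to $\mc{L}_s$.
It follows that $\partial_vF=0$ for every vector $v$ annihilated by $\mc{L}_s$,
which means $F\in\mathrm{Sym}^r\mc{L}_s$. Thus $\mc{N}_r/\mc{N}_{r+1}$ embeds in
$\bigoplus_{s\in S}\mathrm{Sym}^r\mc{L}_s$. This is also true for $r=0$.
Summing over $r<b$, we get
\begin{equation} \label{upper}
\codim\mc{N}_b\ \le\ \binom{b-1+\rho}{\rho}|S|\ \le\ b^\rho\,|S| .
\end{equation}

By \eqref{lower} and \eqref{upper}, $\rho\ge e/2$. Take $s$ with $\dim\mc{L}_s=\rho$.
The space $I(S)_{R^4\lmd}$ contains $p_1,\ldots,p_c$, so the gradients of its members
at $s$ span a space of dimension
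\[
c+\rho\ \ge\ n-\lfloor e/2\rfloor .
\]
From a basis of $I(S)_{R^4\lmd}$ in $\F[x]$, select $n-\lfloor e/2\rfloor$ polynomials
with independent gradients at $s$. Let $\Delta'$ be a maximal minor of their Jacobian
matrix with $\Delta'(s)\ne0$. The set $S'$ contains $s$ and is $\Gamma$-stable, hence
admissible. The selected polynomials and $\Delta'$ form the required chart.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $T=T(n,\ell,d)$. We first show that, for every nonempty admissible set $S_0$,
some polynomial of degree at most $T$ is nonzero at exactly one point of $S_0$.

Start from the chart of type $(n,d)$ and apply Proposition~\ref{pro:half}
$r=\lfloor\log_2n\rfloor+1$ times. This gives nonempty sets
\[
S_i=\{s\in S_{i-1}:\ \Delta_i(s)\ne0\},\qquad\deg\Delta_i\le nR^{4i}d\qquad(1\le i\le r),
\]
and $S_r$ has a chart of type $(0,R^{4r}d)$. So the points of $S_r$ are nonsingular zeros of
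$n$ polynomials of degree at most $R^{4r}d$. By Lemma~\ref{lem:bez}, some $B$ of degree at most
$nR^{4r}d$ is nonzero at exactly one point of $S_r$. Then $\Delta_1\cdots\Delta_rB$
is nonzero at exactly one point of $S_0$. Its degree is at most
$3nR^{4r}d\le R^{4r+1}d=T$.

Now let $S$ be admissible, and suppose the evaluations at its points are linearly dependent on
$\cpx[x]_T$. Let $S_0$ be the set of points that occur with a nonzero coefficient in some
linear relation. It is nonempty and $\Gamma$-stable, hence admissible.
Take $P\in\cpx[x]_T$ that is nonzero at exactly one point $s$ of $S_0$.
Applying to $P$ a relation in which $s$ occurs gives a contradiction.
\end{proof}

\section{Flat Truncation in Lasserre's Hierarchy}
\label{sec:flat}

The minimizers of \eqref{pop} are defined by the $m+1$ inequalities
\[
f_{min}-f\ge0,\quad g_1\ge0,\ \ldots,\ g_m\ge0 .
\]
Theorem~\ref{thm:main} does not depend on coefficients, so it applies although
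$f_{min}$ is unknown. Put
\[
\tau:=T(n,m+1,d),\qquad t^*:=\tau+d_g .
\]

\begin{theorem} \label{thm:flat}
Suppose $S_{min}$ is finite.
\begin{itemize}
\item[i)] The moment sequence of any probability measure on $S_{min}$ satisfies \eqref{flat}
for all $t\ge t^*$, and the common rank is the number of its atoms.

\item[ii)] If an optimizer of \eqref{mom}, at any order $k$, has a flat truncation,
then it has one of degree at most $t^*$ that yields the same minimizers.

\item[iii)] Suppose the archimedean condition holds and $\{y^{(k)}\}$ is asymptotically optimal.
For every $t\ge t^*$, the sequence $\{y^{(k)}|_{2t}\}$ is bounded, and each of its limit
points satisfies \eqref{flat} and is represented by a probability measure on $S_{min}$.
\end{itemize}
\end{theorem}

\begin{proof}
i) Let $S$ be the support of the measure. Theorem~\ref{thm:main}, with $\F=\re$, gives
$H_S(t)=|S|$ for $t\ge\tau$. Now use \eqref{rank=H}.

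ii) Suppose an optimizer $y$ has a flat truncation of degree $t>t^*$. Then $y|_{2t}$ is
represented by a probability measure on $S_{min}$. By i), $y|_{2t^*}$ is flat with the same
rank and the same atoms. Note that $t^*\ge\max\{d_f,d_g\}$.

iii) Take $t'\ge t$ that satisfies \eqref{nie-bound}. By \cite[Theorem~3.3]{Nie13}, the sequence
$\{y^{(k)}|_{2t'}\}$ is bounded and its limit points are represented by probability measures on
$S_{min}$. Passing to a subsequence shows that every limit point of $\{y^{(k)}|_{2t}\}$ is a
truncation of one of them. Apply i).
\end{proof}

\begin{remark}
1) Part ii) and its proof apply equally to the Schm\"udgen type and Jacobian relaxations.
So the flat truncations provided by \cite[Theorems~2.2 and~2.6, Corollary~4.3]{Nie13}
can all be taken of degree at most $t^*$.
2) For fixed $d$, and $m$ polynomial in $n$, the matrix $M_{t^*}$ has size $2^{O(n\log^2n)}$.
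The matrix prescribed by \eqref{nie-bound} can have size $2^{\Omega(n^2)}$.
3) There is also a test for finiteness in a degree that is known in advance.
Let $y$ be the moment sequence of a measure whose support is all of $S_{min}$.
Then $S_{min}$ is finite if and only if $\rank M_\tau(y)=\rank M_{\tau+1}(y)$,
because the Hilbert function of an infinite set is strictly increasing.
\end{remark}

\section{Some Applications}
\label{sec:app}

\subsection{Finite real varieties}

The real radical of an ideal of $\re[x]$ is the ideal of all real polynomials that vanish on
its real zeros. When there are finitely many real zeros, it is the ideal computed by
the moment method of Lasserre, Laurent and Rostalski \cite{LLR08}.

\begin{cor} \label{cor:radical}
Let $J\subseteq\re[x]$ be generated by polynomials of degree at most $d$, and suppose its set
$S$ of real zeros is finite. Put $T=T(n,1,2d)$.
\begin{itemize}
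\item[i)] For any graded monomial order, the reduced Gr\"obner basis of the real radical of $J$
has degree at most $T+1$.

\item[ii)] Every polynomial that is nonnegative on $S$ is congruent, modulo the real radical,
to the square of a polynomial of degree at most $T$.

\item[iii)] An irreducible complex variety $Y$ of dimension $r$ contains at most
$\deg(Y)\binom{T+r}{r}$ points of $S$.
\end{itemize}
\end{cor}

\begin{proof}
Since $H_S(T)=|S|$, all standard monomials have degree at most $T$. This gives i).
For ii), interpolate the square roots of the values. For iii), note that
$|S\cap Y|=H_{S\cap Y}(T)\le H_Y(T)$, and use Chardin's inequality \cite{Cha89}
\begin{equation} \label{chardin}
H_Y(t)\ \le\ \deg(Y)\binom{t+r}{r},
\end{equation}
which holds for every irreducible variety $Y$ of dimension $r$.
\end{proof}

\subsection{Components of positive dimension}

By Example~\ref{ex:fermat}, Corollary~\ref{cor:radical}~i) fails already for curves.
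What survives in all dimensions is a statement at the generic point of each component.
For components of a complex zero set, part i) below holds with $n(d-1)$ in place of $T$,
by Chardin and Philippon \cite{CP99}. A component of a real radical, however,
may lie deep inside the singular locus of the complex zero set.

\begin{theorem} \label{thm:posdim}
Let $W\subseteq\re^n$ be defined by $\ell$ weak inequalities of degree at most $d$, and put
$T=T(n,\ell,d)$. Let $Z$ be an irreducible component of the Zariski closure of $W$ in $\cpx^n$,
of dimension $r<n$ and degree $\delta$.
\begin{itemize}
\item[i)] For all $t\ge T$, we have $H_Z(t)\ge\delta\binom{t-T+r}{r}$.

\item[ii)] There are $n-r$ real polynomials of degree at most $4n^2T$ that vanish on $Z$
and have independent gradients at a general point of $Z$.
\end{itemize}
\end{theorem}

\begin{proof}
The set $W\cap Z$ is Zariski dense in $Z$. So $Z$ is defined over $\re$, and the set $\Omega$
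of points of $W\cap Z$ on no other component is semialgebraic of dimension $r$.
After a real linear change of coordinates, write $x=(x',x'')$, where $x'=(x_1,\ldots,x_r)$ and
the projection $\pi:Z\to\cpx^r$ to $x'$ is finite of degree $\delta$.
Then $\pi(\Omega)$ has nonempty interior in $\re^r$.

Let $\F_0\subset\re$ be a finitely generated field over which $Z$ and the inequalities are
defined. Choose $a\in\pi(\Omega)$ with coordinates algebraically independent over $\F_0$,
and put $\F=\F_0(a)$. The coordinate ring over $\F$ of the fiber $S=\pi^{-1}(a)$ is isomorphic
to the field $\F_0(Z)$, which has degree $\delta$ over $\F_0(x')\cong\F$.
Hence $S$ is a single $\Gamma$-orbit of $\delta$ points. It contains a point of $\Omega$,
and this point is isolated in $W\cap\{x'=a\}$. By Theorem~\ref{thm:main}, in the
$c=n-r$ variables $x''$, the set $S$ imposes independent conditions in degree $T$.

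i) Take $\delta$ monomials in $x''$, of degree at most $T$, that are linearly independent on $S$.
They are independent over $\cpx[x']$ in $\cpx[Z]$. Indeed, a nontrivial relation could be chosen
with coefficients in $\F_0[x']$, and it would remain nontrivial at $x'=a$.
Multiplying them by the monomials in $x'$ of degree at most $t-T$ proves i).

ii) Put $t=4n^2T$ and $M=2T+1$, and consider the $\cpx[x']$-linear map
\[
\Psi:\cpx[x]\to\cpx[Z]^{c+1},\qquad\Psi(P)=(P,\nabla_{x''}P).
\]
Let $L_s\in\cpx[x'']_T$ be Lagrange polynomials for $S$. Combinations of the $L_s^2$ and the
$L_s^2\cdot(x_i-s_i)$, $i>r$, take arbitrary values and $x''$-gradients on $S$.
So there are $(c+1)\delta$ monomials in $x''$, of degree at most $M$, whose images under $\Psi$
are independent on $S$. As in i), it follows that
\[
\dim\Psi(\cpx[x]_t)\ \ge\ (c+1)\,\delta\binom{t-M+r}{r}
\ \ge\ (c+1)\Big(1-\frac{rM}{t}\Big)\delta\binom{t+r}{r}.
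\]
Since $r(c+1)\le n^2$ and $M\le3T$, we have $rM/t<1/(c+1)$. Together with \eqref{chardin},
this gives
\begin{equation} \label{psi}
\dim\Psi(\cpx[x]_t)>c\,H_Z(t).
\end{equation}
Suppose the vectors $\nabla_{x''}P$, for $P\in I(Z)_t$, span a proper subspace of $\cpx(Z)^c$.
Then some $c-1$ of their coordinates determine the remaining one, so
$\dim\Psi(I(Z)_t)\le(c-1)H_Z(t)$. As $I(Z)_t$ has codimension $H_Z(t)$ in $\cpx[x]_t$,
this contradicts \eqref{psi}. So these vectors span $\cpx(Z)^c$,
and we can select the required polynomials from a real basis of $I(Z)_t$.
\end{proof}

\section{Some Discussions}
\label{sec:disc}

For a finite real variety defined in degree $d$, the worst-case interpolation degree
is now known to lie between $n(d-1)$ and $d\,n^{O(\log n)}$.
We have not proved a bound that is polynomial in $n$.
Each of the $\lfloor\log_2n\rfloor+1$ rounds of our proof costs a polynomial factor,
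and removing this loss appears to need another idea.
The constants in \eqref{def:T} are large and were not optimized.
For small $n$ and $d$, the bound \eqref{nie-bound} is the better one.

Theorem~\ref{thm:flat} bounds the degree $t$ of the certificate.
It does not bound the order $k$ at which the certificate first appears in \eqref{mom}.
That order must depend on the coefficients \cite[\S5]{Nie13}.
Under the classical optimality conditions, Huang \cite{Hua26} bounds it in terms of
quantitative data of the problem. Our result shows that degeneracy and ill-conditioning,
however much they raise the order, cannot raise the degree beyond $t^*$.

For systems of equations, there is a stronger question that we leave open.
Suppose forms of degree $d$ have no common real projective zero.
Is this always certified by a sum of squares identity whose degree is polynomial,
or quasi-polynomial, in $n$ and $d$? This would be the real counterpart of Macaulay's bound
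for the Nullstellensatz. Our proof does not give it, because
Proposition~\ref{pro:count} relies on actual real points.

\end{document}
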